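\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=3.2cm]{geometry}
\usepackage[hidelinks]{hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\e}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{thmm}{Theorem}
\renewcommand{\thethmm}{\Alph{thmm}}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{defin}[teo]{Definition}

\title[Optimality of the Brjuno condition]{Optimality of the Brjuno Condition for Neighborhoods of Elliptic Curves and for Saddle Germs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37F50; Secondary 32M25, 32Q57, 37F75}
\keywords{Small divisors, Brjuno condition, linearization, neighborhoods of elliptic curves, holomorphic vector fields, gluing.}

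\begin{document}

\begin{abstract}
We determine the exact arithmetic condition in Arnold's linearization theorem: all the surface neighborhoods of an elliptic curve with a given non-torsion normal bundle of degree zero are linearizable if and only if this bundle satisfies the Brjuno condition. We deduce that the Brjuno condition is also necessary for saddle fixed points in $(\C^2,0)$, and for vector fields in $(\C^3,0)$ whose eigenvalues surround the origin.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the arithmetic threshold in linearization problems with several frequencies. Brjuno \cite{Br} gave a condition on the small divisors that guarantees the convergence of the linearizing series. Yoccoz \cite{Yo} proved that it cannot be weakened for germs of diffeomorphisms of $(\C,0)$, and P\'erez-Marco and Yoccoz \cite{PMY} carried this result over to vector fields in $(\C^2,0)$. Whether the condition remains necessary in higher dimension is a long-standing question, see \cite{Ab}. We answer it affirmatively in three situations, starting with Arnold's problem on neighborhoods of elliptic curves.\\

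Let $E=\C/\Gamma$ be an elliptic curve and let $N$ be a line bundle of degree zero on $E$. There is a unique character $\chi:\Gamma\to\mathbb U(1)$ such that the total space of $N$ is
\[
L=(\C\times\C)/\Gamma,\qquad \gamma\cdot(x,z)=(x+\gamma,\chi(\gamma)z).
\]
A \textbf{neighborhood of type $(E,N)$} is a germ of smooth complex surface along a copy of $E$ with normal bundle $N$. It is \textbf{linearizable} if it is biholomorphic to the germ of $L$ along the zero section. We measure the distance from $N^{n}$ to the trivial bundle by
\[
\e(n)=\min\{|\delta|\;;\;\delta\in\C,\ \chi(\gamma)^n=e^{i\Re(\delta\gamma)}\text{ for all }\gamma\in\Gamma\},
\]
and we put $\omega(K)=\min_{1\le n\le K}\e(n)$. A non-torsion bundle $N$ satisfies the \textbf{Brjuno condition} if
\begin{equation}\label{B}\tag{B}
\sum_{k\ge1}2^{-k}\log\frac1{\omega(2^k)}<+\infty .
\end{equation}

\begin{thmm}\label{A}
Let $N$ be a non-torsion line bundle of degree zero on an elliptic curve $E$.
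\begin{enumerate}
\item If $N$ satisfies \eqref{B}, every neighborhood of type $(E,N)$ is linearizable.
\item If $N$ does not satisfy \eqref{B}, there is a neighborhood of type $(E,N)$ that is not linearizable. It retracts holomorphically onto $E$, and every open set containing $E$ contains smooth compact curves disjoint from $E$.
\end{enumerate}
\end{thmm}

Arnold \cite{Ar} showed that for non-torsion $N$ all neighborhoods are formally linearizable, and that they are linearizable under a Diophantine condition. Sufficient conditions of Brjuno type are due to Gong and Stolovitch \cite{GS}, so the novelty lies in assertion (2). Non-linearizable neighborhoods were constructed by Arnold and by Ueda \cite{Ue} for bundles extremely close to torsion, and Filip and Tosatti \cite{FT} recently found some inside rational surfaces. When $\chi$ is trivial on a primitive vector of $\Gamma$, one obtains sharp examples by suspending the germs of Yoccoz. These special bundles only fill countably many circles in the real $2$-torus $\mathrm{Pic}^0(E)$. For the other bundles, we know of no earlier necessary condition beyond those of Cremer type, which leave open the whole range where the terms of \eqref{B} tend to zero and their sum diverges.\\

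For a linear map $\Lambda=\mathrm{diag}(\lambda_1,\dots,\lambda_d)$, resp.\ a linear vector field $X=\sum a_jz_j\partial_{z_j}$, we denote by $\Omega(K)$ the minimum of
\[
|\lambda^m-\lambda_j|,\quad\text{resp.}\quad |m\cdot a-a_j|,\qquad m\in\N^d,\quad 2\le |m|\le K,\quad 1\le j\le d .
\]
The linear part is \textbf{non-resonant} if $\Omega$ does not vanish, and it satisfies the Brjuno condition if moreover \eqref{B} holds with $\Omega$ in place of $\omega$. Brjuno's theorem asserts that every holomorphic germ with such a linear part is then holomorphically linearizable, see \cite{Br}, and \cite{Po} for maps. We obtain the following converses.

\begin{thmm}\label{TB}
Let $\Lambda=\mathrm{diag}(\lambda_1,\lambda_2)$ be non-resonant, with $0<|\lambda_1|<1<|\lambda_2|$. Every germ of biholomorphism of $(\C^2,0)$ with linear part $\Lambda$ is linearizable if and only if $\Lambda$ satisfies the Brjuno condition.
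\end{thmm}

\begin{thmm}\label{TC}
Let $X=\sum_{j=1}^3a_jz_j\partial_{z_j}$ be non-resonant, with $0$ in the interior of the triangle $a_1a_2a_3$. Every germ of holomorphic vector field on $(\C^3,0)$ with linear part $X$ is linearizable if and only if $X$ satisfies the Brjuno condition.
\end{thmm}

For maps of $(\C^2,0)$ there are no small divisors when both multipliers lie on the same side of the unit circle. When exactly one of them lies on the circle, the product of a germ of Yoccoz with a linear map shows that the Brjuno condition is necessary. Thus Theorem~\ref{TB} settles the question in dimension two except when $|\lambda_1|=|\lambda_2|=1$. We do not treat that case.\\

Our method resembles the construction of complete families of foliations by Mar\'{\i}n, Mattei and Salem \cite[\S2.3]{MMS}. They cut a neighborhood of a divisor into pieces, trivialize deformations piece by piece, and produce new surfaces by changing the gluing on the overlaps. Here we glue two pieces. The first is an arbitrary, very small deformation of a neighborhood of $E$. The second is an explicit model attached to one small divisor, which contains a compact curve. No gluing is available along the whole boundary of the first piece. However, the model only touches it along a slit part of that boundary, which has a Stein neighborhood, and there the deformation is trivial.

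The resulting Proposition~\ref{reglue} is the heart of the proof. It enlarges a neighborhood by a factor governed by one term of the Brjuno series, while keeping it close to the linear one. In Section~\ref{S3} we iterate it along an infinite chain of models. Working backwards, one scale at a time, is the strategy of Yoccoz and P\'erez-Marco \cite{Yo,PM}, whose gluings rest on one-dimensional uniformization. The compact curves are the materialized resonances of Arnold and of Ilyashenko and Pyartli \cite{Ar,IP}.

In Section~\ref{S4} we pass from neighborhoods to germs by means of the Newlander--Nirenberg theorem, as in \cite{PMY}, and we conclude the three proofs.

\section{Regluing of neighborhoods}\label{S2}

\subsection{Flat structures}
We write $z=e^y$. The complement of $E$ in $L$ is the quotient of $\C^2\ni(x,y)$ by the group of translations
\[
G=\{(\gamma,i\alpha)\;;\;\gamma\in\Gamma,\ \alpha\in\R,\ e^{i\alpha}=\chi(\gamma)\}.
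\]
The set $L_R^*=\{0<|z|<R\}\subset L$ is covered by the half-space $H_R=\{\Re y<\log R\}$. We denote by $J_0$ the standard complex structure.

\begin{lema}\label{ext}
Let $U\subset\C^n$ be open and let $J$ be an integrable almost complex structure of class $C^3$ on $U\setminus\{z_1\cdots z_k=0\}$. Assume that, in the coordinates $(\log z_1,\dots,\log z_k,z_{k+1},\dots,z_n)$, the derivatives of order $0$ to $3$ of $J-J_0$ are $O(\prod_{j\le k}|z_j|^{m_j})$ locally uniformly on $U$, with all $m_j\ge5$. Then $J$ extends to an integrable $C^3$ structure on $U$, having the same $3$-jet as $J_0$ along $\{z_1\cdots z_k=0\}$. It admits holomorphic charts of class $C^2$.
\end{lema}

\begin{proof}
Going back to the frame $\partial_{z_j},\partial_{\bar z_j}$ costs at most one power of each $|z_j|$, and so does each derivation. Hence the derivatives of order at most $3$ of $J-J_0$ in the standard coordinates are $O(\prod|z_j|^{m_j-4})$. This gives the extension, which is integrable by continuity. The last assertion is the Newlander--Nirenberg theorem with finite regularity \cite{NW}.
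\end{proof}

From now on $M\geq5$ is a fixed integer.

\begin{defin}
An \textbf{$M$-flat structure} is an integrable almost complex structure $J$ of class $C^3$ on some $L_R^*$ such that, in the coordinates $(x,y)$, the derivatives of order $0$ to $3$ of $J-J_0$ are $O(|z|^M)$.
\end{defin}

By Lemma~\ref{ext} such a $J$ extends across $E$, which remains a complex curve with the same structure. Since $\bar\partial_Jz$ vanishes to order at least two along $E$, the form $dz$ is a holomorphic local frame of the conormal bundle. Thus $J$ defines a neighborhood $S_J$ of type $(E,N)$.\\

To a pair $\mu=(\mu_1,\mu_2)$ of functions on $L_R^*$ with $|\mu_2|<1$ we associate the almost complex structure $J_\mu$ whose $(1,0)$-forms are spanned by
\[
dx\qquad\text{and}\qquad\theta_\mu=dy+\mu_1\,d\bar x+\mu_2\,d\bar y .
\]
It is integrable if and only if $dx\wedge\theta_\mu\wedge d\theta_\mu=0$. We use the weighted H\"older norm
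\[
\|\mu\|_R=\big\|(R/|z|)^M\mu\big\|_{C^{3,1/2}(H_R)} .
\]
We say that $\mu$ is \textbf{admissible} on $L_R^*$ if it is $C^\infty$, if $\|\mu\|_R\le\frac12$ and if $J_\mu$ is integrable. The homothety $z\mapsto\kappa z$, $\kappa>0$, carries admissible pairs on $L_R^*$ to admissible pairs on $L_{\kappa R}^*$ with the same norm.

\subsection{Trivialization on tubes}
The following lemma expresses the rigidity of the overlap, with constants that do not depend on its periods. We put
\[
T_\rho=\{\xi\in\C^2\;;\;|\Re\xi-(0,\pi)|<\rho\}.
\]

\begin{lema}\label{tube}
There are absolute constants $\eta_0,C_0>0$ with the following property. Let $G_0\subset i\R^2$ be a lattice having a fundamental domain of diameter at most $1$. Let $J$ be a smooth, integrable, $G_0$-invariant almost complex structure on $T_6$ such that
\[
\eta:=\|J-J_0\|_{C^{3,1/2}(T_6)}\le\eta_0 .
\]
Then there is a smooth $G_0$-invariant function $u$ on $T_5$ such that $\xi_1+u$ is $J$-holomorphic and $\|u\|_{C^{4,1/2}(T_4)}\le C_0\eta$.
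\end{lema}

We shall use H\"ormander's estimate in the following form, which is \cite[Ch.~VIII, \S6]{De} applied to the anticanonical bundle. Let $V$ be a Stein manifold, $dV$ a smooth volume form, and $\varphi$ a smooth function such that $\vartheta=i\partial\bar\partial\varphi+\mathrm{Ric}(dV)$ is positive. For any smooth $\bar\partial$-closed $(0,1)$-form $v$ for which the right-hand side below is finite, there is a smooth $u$ with
\begin{equation}\label{hor}
\bar\partial u=v,\qquad\int_V|u|^2e^{-\varphi}dV\le\int_V|v|_\vartheta^2\,e^{-\varphi}dV .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{tube}]
Here $C$ denotes absolute constants.

\medskip
\textit{-Step 1: the $L^2$ estimate.} Let $V=T_5/G_0$, endowed with $J$, let $dV$ be the Lebesgue measure, and let $\varphi=|\Re\xi-(0,\pi)|^2$. For $J=J_0$ the form $i\partial\bar\partial\varphi$ is constant and positive, and in general it differs from that form by at most $C\eta$. So for small $\eta_0$ the function $1/(25-\varphi)$ is a strictly plurisubharmonic exhaustion of $V$, and $V$ is Stein.

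In the smooth frame $(d\xi_1)^{1,0}\wedge(d\xi_2)^{1,0}$ of the canonical bundle, the Chern connection of the metric defined by $dV$ is given by a smooth expression in $J$ and its first derivatives, which vanishes for $J=J_0$. Hence $|\mathrm{Ric}(dV)|\le C\eta$. After decreasing $\eta_0$, the form $\vartheta$ is therefore bounded below by an absolute constant.

The form $v=-\bar\partial_J\xi_1$ is $G_0$-invariant and $\bar\partial_J$-closed, and $|v|\le C\eta$. By \eqref{hor} there is $u$ on $V$ such that $\xi_1+u$ is $J$-holomorphic and
\[
\int_V|u|^2dV\le C\eta^2\sigma,
\]
where $\sigma$ is the covolume of $G_0$. A unit disc of $i\R^2$ meets at most $4\pi/\sigma$ translates of the fundamental domain. Consequently $\|u\|_{L^2(B)}\le C\eta$ for every unit ball $B\subset T_5$.

\medskip
\textit{-Step 2: regularity.} Let $\mathcal Lf$ be the contraction of the $2$-form $d(df\circ J)$ with the Euclidean K\"ahler form. For $J=J_0$ this is a non-zero multiple of the Laplacian. So $\mathcal L$ is a real, uniformly elliptic operator of order two, whose coefficients are bounded in $C^{2,1/2}$. It annihilates $J$-holomorphic functions. Thus $\mathcal Lu=-\mathcal L\xi_1$, and $\|\mathcal L\xi_1\|_{C^{2,1/2}}\le C\eta$. The interior Schauder estimates on the unit balls centered in $T_4$, together with Step~1, give the required bound.
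\end{proof}

\subsection{The regluing operation}
We call \textbf{scale} an integer $q\ge1$ such that $\e=\e(q)$ satisfies $0<\e\le e^{-\sqrt q}$. For each scale we fix $\delta\in\C$ realizing the minimum $\e$, and we set
\[
\ell(x)=\Re(\delta x),\qquad w=z^qe^{-i\ell(x)},\qquad r=e^{6/q},\qquad R=\e^{-1/(2q)} .
\]
The function $w$ is well defined on $L$. It is holomorphic along the fibers of $L\to E$, but not on $L$. We also consider
\[
K_q=\{w=-1\},\qquad
\iota_q:\{|z|\le e^{-1/q}\}\to L,\quad(x,z)\mapsto\big(x,\,z(1-w)^{-1/q}\big),
\]
using the principal branch. The set $K_q$ is a smooth compact real surface contained in $\{|z|=1\}$. The map $\iota_q$ is a smooth embedding. As $|w|\le1/e$ on its domain, it takes values in $\{|w|<1\}$ and
\begin{equation}\label{iota}
|z\circ\iota_q|\le e^{1/q}|z| .
\end{equation}

\begin{prop}\label{reglue}
There is a constant $A\ge M$, depending only on $\Gamma$ and $M$, with the following property. Let $q\ge A$ be a scale and let $\mu$ be admissible on $L_r^*$, with $\|\mu\|_r\le\e^A$. Then there is an admissible pair $\mu^\sharp$ on $L_R^*$ such that
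\begin{enumerate}[(a)]
\item $\|\mu^\sharp\|_R\le\e^{1/3}$,
\item $K_q$ is a complex curve for $J_{\mu^\sharp}$,
\item $\iota_q$ is holomorphic from $J_\mu$ to $J_{\mu^\sharp}$ on $\{0<|z|\le e^{-1/q}\}$.
\end{enumerate}
\end{prop}

\begin{proof}
The letter $C$ denotes constants depending only on $\Gamma$ and $M$, and $A$ is taken large with respect to them. Since $A\le q\le\log^2(1/\e)$, the number $\e$ is small, and any fixed power of $q$ is smaller than any fixed negative power of $\e$. We write $t=\log|w|$.

\medskip
\textit{-Step 1: trivialization on a slit shell.} Consider
\[
\mathcal V=\{|t|<1,\ w\notin\R_+\}\subset L_r^* .
\]
We claim that there is a smooth function $u$ on $\mathcal V$ such that $y+u$ is locally $J_\mu$-holomorphic and
\begin{equation}\label{uest}
\|u\|_{C^{4,1/2}(B)}\le\e^{-C}\|\mu\|_r
\end{equation}
on every ball $B\subset\C^2$ lying over $\mathcal V$.

As $\delta\ne0$, the functions
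\[
\xi_1=qy,\qquad\xi_2=-iqy-\delta x
\]
are linear coordinates on $\C^2$, and $w=e^{\Re\xi_1+i\Re\xi_2}$. This change of coordinates has norm at most $Cq$, and its inverse has norm at most $C/\e$. The group $G$ preserves $\Re\xi_1$ and changes $\Re\xi_2$ by multiples of $2\pi$. The subgroup $G_0$ preserving $\Re\xi_2$ is a discrete subgroup of $i\R^2$ in the coordinates $\xi$. For $\gamma\in\Gamma$ it contains the translation $(x,y)=(q\gamma,i\ell(\gamma))$, that is
\[
\xi=iq\big(\Re(\delta\gamma),-\Im(\delta\gamma)\big).
\]
So $G_0$ contains a lattice isometric to $q\delta\Gamma$. It is therefore a lattice, and its Voronoi cell has diameter at most $Cq\e\le1$.

After subtracting a multiple of $2\pi$ from $\xi_2$, a given connected component of $\mathcal V$ is the quotient by $G_0$ of
\[
\{|\Re\xi_1|<1,\ 0<\Re\xi_2<2\pi\}\subset T_4 .
\]
Moreover $T_6\subset\{\Re\xi_1<6\}=H_r$. In the coordinates $\xi$ we have
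\[
\|J_\mu-J_0\|_{C^{3,1/2}(T_6)}\le\e^{-C}\|\mu\|_r\le\eta_0 .
\]
We apply Lemma~\ref{tube} and divide the resulting function by $q$. Doing this on each component of $\mathcal V$ proves the claim.

\medskip
\textit{-Step 2: gluing to the linear structure.} Let $\varrho$ be a smooth function of $t$, equal to $1$ for $t\le-\e$ and to $0$ for $t\ge0$, whose $k$-th derivative is $O(\e^{-k})$ for $k\le5$. The function $v=\varrho(t)u$ also satisfies an estimate \eqref{uest}. In particular $x$ and $y+v$ are local coordinates on $\mathcal V$. We define
\[
\mu'=\begin{cases}
\mu&\text{on }\{t<-\e\},\\[1mm]
(\partial_{\bar x}v,\ \partial_{\bar y}v)/(1+\partial_yv)&\text{on }\mathcal V,\\[1mm]
0&\text{on }\{t>0\}.
\end{cases}
\]
The second line describes the structure for which $x$ and $y+v$ are holomorphic. It is integrable, and it agrees with the other two lines on the overlaps. Hence $J_{\mu'}$ is a smooth integrable structure on the complement in $L\setminus E$ of the slit $\{w\in[e^{-\e},1]\}$.

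Let $p$ be a point where $|1-w|\ge\e^{1/2}/2$, and let $B_p\subset\C^2$ be the ball of radius $\e^2$ centered at a lift of $p$. Then $B_p$ lies over one of the three open sets above. Indeed $t$ and $\arg w$ vary by at most $Cq\e^2<\e/2$ on $B_p$, and if $|t(p)|\le2\e$ then $\arg w(p)$ is at distance at least $\e^{1/2}/4$ from $2\pi\Z$. It follows that
\begin{equation}\label{mup}
\big\|(r/|z|)^M\mu'\big\|_{C^{3,1/2}(B_p)}\le\e^{-C}\|\mu\|_r .
\end{equation}

\medskip
\textit{-Step 3: sending the slit to infinity.} We take a second copy of $L$, on which we write $Y,Z,W$ instead of $y,z,w$. There $L_R^*=\{0<|W|<\e^{-1/2}\}$. Put $\nu=i\bar\delta/(2q)$. The local function $Z^{-q}+e^{-i\ell(x)}$ satisfies
\[
d\big(Z^{-q}+e^{-i\ell(x)}\big)\equiv-qZ^{-q}\,(dY+\nu W\,d\bar x)\mod dx .
\]
So the pair $(\nu W,0)$ defines an integrable structure, the \textbf{resonant model}, for which this function is holomorphic. Its zero set is $\{W=-1\}=K_q$.

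On $P=L_R^*\cap\{\Re W>-3/4\}$ we consider the local diffeomorphism
\[
\Pi(x,Y)=(x,y),\qquad y=Y-\tfrac1q\log(1+W).
\]
It satisfies
\[
w\circ\Pi=\frac W{1+W},\qquad|1-w\circ\Pi|=\frac1{|1+W|}\ge\frac{\e^{1/2}}2 ,
\]
so its image avoids the slit. Modulo $dx$ we have
\[
(1+W)\,dy\equiv dY+\nu W\,d\bar x,\qquad(1+\overline W)\,d\bar y\equiv d\overline Y-\nu\overline W\,d\bar x .
\]
Therefore $\Pi^*J_{\mu'}=J_{\mu^\sharp}$, where, with $\rho=(1+W)/(1+\overline W)$,
\begin{equation}\label{sharp}
\mu^\sharp=(\nu W,0)+\Big((1+W)\,\mu_1'\circ\Pi-\nu\overline W\rho\,\mu_2'\circ\Pi\,,\ \rho\,\mu_2'\circ\Pi\Big).
\end{equation}
Where $\Re W<-1/2$ we have $|w\circ\Pi|>1$, so the second term of \eqref{sharp} vanishes. We extend $\mu^\sharp$ by $(\nu W,0)$ to all of $L_R^*\cap\{\Re W<-1/2\}$. This yields a smooth integrable structure on $L_R^*$.

Near $K_q$ it is the resonant model, which proves (b). The map $\iota_q$ takes values in $\{\Re W>-1/2,\ |W|<1\}$ and satisfies $\Pi\circ\iota_q=\mathrm{id}$. As $\mu'=\mu$ near $\{t\le-1\}$, we obtain (c).

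\medskip
\textit{-Step 4: the estimate.} We have
\[
(R/|Z|)^MW=\e^{-1/2}\,e^{(q-M)(\Re Y-\log R)}\,e^{i(q\Im Y-\ell(x))},
\]
and $q\ge M$. Hence $\|(\nu W,0)\|_R\le Cq^3\e^{1/2}$.

To bound the second term of \eqref{sharp}, let $B$ be the intersection of $H_R$ with a ball of radius $\e^3$ centered in $H_R$. The function $W$ varies by at most $Cq\e^{5/2}$ on $B$. If $\Re W<-5/8$ at the center, the second term vanishes on $B$. Otherwise $B$ lies over $P$, and $\Pi(B)$ is contained in a ball $B_p$ of Step~2. We then write
\[
(R/|Z|)^M\,\mu'\circ\Pi=(R/r)^M\,|1+W|^{-M/q}\,\big((r/|z|)^M\mu'\big)\circ\Pi .
\]
Here $(R/r)^M\le\e^{-1/2}$ and $1/4\le|1+W|\le2\e^{-1/2}$. Thus the derivatives of order $1$ to $4$ of $\Pi$ are bounded by $\e^{-C}$, and so are the derivatives of order $0$ to $4$ of the functions $|1+W|^{-M/q}$, $1+W$, $\rho$ and $\nu\overline W\rho$. By \eqref{mup}, the weighted norm on $B$ of the second term of \eqref{sharp} is at most $\e^{-C}\|\mu\|_r$. Passing from balls of radius $\e^3$ to $H_R$ multiplies the H\"older norm by at most $C\e^{-3/2}$. Finally
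\[
\|\mu^\sharp\|_R\le Cq^3\e^{1/2}+\e^{-C}\|\mu\|_r\le Cq^3\e^{1/2}+\e^{A-C}.
\]
For $A$ large this is at most $\e^{1/3}\le\frac12$, which gives (a) and the admissibility of $\mu^\sharp$.
\end{proof}

\section{Non-linearizable neighborhoods}\label{S3}

In this section $N$ is a non-torsion bundle that does not satisfy \eqref{B}.

\subsection{Selection of the scales}
We first check that the divergence of the Brjuno series is carried by widely separated scales.

\begin{lema}\label{scales}
For any $A>0$ there are scales $A\le q_1<q_2<\cdots$ such that, writing $\e_j=\e(q_j)$ and $\beta_j=q_j^{-1}\log(1/\e_j)$, we have
\[
\e_{j+1}^{1/3}\le\e_j^A,\qquad\sum_j\frac1{q_j}<+\infty,\qquad\sum_j\beta_j=+\infty .
\]
\end{lema}

\begin{proof}
Call $q$ a record if $\e(q)<\e(n)$ for all $1\le n<q$, and let $Q$ be the set of scales that are records. For each $k$ there is a record $n_k\le2^k$ with $\e(n_k)=\omega(2^k)$. The indices $k$ for which $\log(1/\omega(2^k))\le2^{k/2}$ contribute a finite amount to \eqref{B}. For the other ones $n_k\in Q$. Since $\sum_{2^k\ge q}2^{-k}\le2/q$, we deduce
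\[
\sum_{q\in Q}\frac1q\log\frac1{\e(q)}=+\infty .
\]

Let $q<q'$ be elements of $Q$, and let $\delta,\delta'$ realize $\e(q),\e(q')$. The number $q'\delta-q\delta'$ belongs to the lattice $\{\zeta\in\C\;;\;\Re(\zeta\gamma)\in2\pi\Z\text{ for all }\gamma\in\Gamma\}$. It is not zero, because $|\delta'|<|\delta|$. Its modulus is at most $2q'\e(q)$, so there is $c>0$, depending only on $\Gamma$, such that
\[
q'\ge c/\e(q)\ge c\,e^{\sqrt q}.
\]
For large $q$ this implies $q'\ge2q$, and also
\[
\log\frac1{\e(q')}\ge\sqrt{q'}\ge\sqrt{c/\e(q)}\ge3A\log\frac1{\e(q)} .
\]
It suffices to enumerate $Q$ after removing finitely many elements.
\end{proof}

\subsection{Accumulation of compact curves}
We now apply the regluing operation at all these scales.

\begin{teo}\label{main}
For every $M\ge5$ there is an $M$-flat structure $J=J_\mu$ having smooth compact complex curves, disjoint from $E$, on which the maximum of $|z|$ is arbitrarily small. The neighborhood $S_J$ is not linearizable, and $x:S_J\to E$ is a holomorphic retraction.
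\end{teo}

\begin{proof}
We take $A$ from Proposition~\ref{reglue} and the scales $q_j$ from Lemma~\ref{scales}. We write $r_j=e^{6/q_j}$ and $R_j=e^{\beta_j/2}$ for the corresponding radii, and we denote by $h_j$ the homothety of ratio $r_j/R_{j+1}$.

\medskip
\textit{-Step 1: finite chains.} Fix $n\ge1$. We define pairs $\mu^{j,n}$ on $L_{R_j}^*$ by downward induction on $j$:
\[
\mu^{n+1,n}=0,\qquad\mu^{j,n}=\big(h_{j*}\,\mu^{j+1,n}\big)^\sharp\quad\text{at the scale }q_j .
\]
At each stage $\|h_{j*}\mu^{j+1,n}\|_{r_j}\le\e_{j+1}^{1/3}\le\e_j^A$. So Proposition~\ref{reglue} applies, and $\mu^{j,n}$ is admissible with $\|\mu^{j,n}\|_{R_j}\le\e_j^{1/3}$.

\medskip
\textit{-Step 2: the curves.} Put
\[
s_m=\sum_{j=1}^{m-1}\Big(\frac{\beta_{j+1}}2-\frac7{q_j}\Big).
\]
By Lemma~\ref{scales}, $s_m$ tends to $+\infty$. Hence infinitely many $m$ satisfy $s_m\ge s_j$ for all $j\le m$. For such an $m$ we define
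\[
K^{m,m}=K_{q_m},\qquad K^{j,m}=\iota_{q_j}\big(h_j(K^{j+1,m})\big)\quad(1\le j<m).
\]
Let us check by downward induction that this makes sense and that
\begin{equation}\label{depth}
\log|z|\le s_j-s_m\quad\text{on }K^{j,m}.
\end{equation}
This is true for $j=m$. If it holds for $j+1$, then on $h_j(K^{j+1,m})$ we have
\[
\log|z|\le s_{j+1}-s_m+\frac6{q_j}-\frac{\beta_{j+1}}2=s_j-s_m-\frac1{q_j}\le-\frac1{q_j}.
\]
So this set lies in the domain of $\iota_{q_j}$, and \eqref{iota} gives \eqref{depth} for $j$.

The smooth compact surface $K^{1,m}\subset L_{R_1}^*$ is contained in $\{|z|\le e^{-s_m}\}$, and it does not depend on $n$. By assertions (b) and (c) of Proposition~\ref{reglue}, it is a complex curve for $J_{\mu^{1,n}}$ for every $n\ge m$.

\medskip
\textit{-Step 3: the limit.} The norms $\|\mu^{1,n}\|_{R_1}$ are bounded by $\frac12$. A subsequence therefore converges in $C^3$, on compact subsets of $L_{R_1}^*$, to a pair $\mu$ whose derivatives of order $0$ to $3$ are $O(|z|^M)$. The integrability equation passes to the limit, so $J=J_\mu$ is $M$-flat. The tangent planes of each $K^{1,m}$ remain $J$-invariant, so these surfaces are complex curves of $S_J$. The map $x$ is holomorphic off $E$ by the definition of $J_\mu$, hence everywhere.

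It remains to observe that $E$ is the only irreducible compact curve of $L$. On any other one, the subharmonic function $\log|z|$ would be a finite constant. Such a curve would be a finite cover of $E$, of some degree $d$, over which $N$ has a nowhere vanishing section. The norm of this section would trivialize $N^d$, which is impossible. Thus $S_J$ is not linearizable.
\end{proof}

\section{Neighborhoods versus germs}\label{S4}

\subsection{Comparison of the small divisors}
Let $\Lambda=\mathrm{diag}(\lambda_1,\lambda_2)$ with $0<|\lambda_1|<1<|\lambda_2|$. We write $\lambda_1=e^{2\pi i\tau}$, and we define $b>0$ by $|\lambda_1|^b|\lambda_2|=1$. In the coordinates
\begin{equation}\label{coord}
z_1=e^{2\pi ix},\qquad z=z_2\,e^{2\pi ibx},
\end{equation}
the quotient $(\C^*\times\C)/\langle\Lambda\rangle$ becomes the space $L$ associated with
\[
\Gamma=\Z+\tau\Z,\qquad\chi(1)=e^{2\pi ib},\qquad\chi(\tau)=\lambda_2e^{2\pi ib\tau},
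\]
and $|z|=|z_1|^b|z_2|$. We call $(E,N)$ the \textbf{pair associated with $\Lambda$}. For fixed $\lambda_1$, the same formulas make sense for all $\lambda_2\in\C^*$, and they define an isomorphism of Lie groups $\C^*/\lambda_1^\Z\to\mathrm{Pic}^0(E)$. In particular every pair $(E,N)$ is associated with some $\Lambda$, since we may multiply $\lambda_2$ by a power of $\lambda_1$ to get $|\lambda_2|>1$.

Let now $X$ be as in Theorem~\ref{TC}. Multiplying it by a constant and ordering the variables, we may assume that $a_3=1$ and $\Im a_1>0>\Im a_2$. We associate with $X$ the map $\Lambda$ given by $\lambda_j=e^{2\pi ia_j}$, and we take $\tau=a_1$. Then
\begin{equation}\label{bc}
ba_1+a_2+c=0
\end{equation}
for some real number $c$. It is positive because $0$ is interior to the triangle.

\begin{lema}\label{arith}
The map $\Lambda$, resp.\ the vector field $X$, is non-resonant if and only if $N$ is non-torsion. In that case it satisfies the Brjuno condition if and only if $N$ does.
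\end{lema}

\begin{proof}
Two invariant Riemannian distances on $\mathrm{Pic}^0(E)$ are comparable. So, up to bounded factors, $\e(n)$ equals
\[
\min\Big(1,\ \min_{k_1\in\Z}|\lambda_1^{k_1}\lambda_2^n-1|\Big),\quad\text{resp.}\quad\min\Big(1,\ \min_{k_1,k_3\in\Z}|k_1a_1+na_2+k_3|\Big).
\]
Let $k$ be a non-zero integer vector such that $|\lambda^k-1|$, resp.\ $|k\cdot a|$, is below a small fixed threshold. Then $k$ is very close to the real line spanned by $(b,1)$, resp.\ by $(b,1,c)$. Hence $k_2\ne0$, all the entries of $k$ have the sign of $k_2$, and $|k|\le C|k_2|$.

Every sufficiently small divisor in the definition of $\Omega(K)$ comes from such a vector $k=m-e_j$. The sum of its entries is positive, so $1\le k_2\le K$. Conversely, every such $k$ with $k_2\geq1$ gives a divisor with $m=k+e_j$. Since $\omega$ and $\Omega$ are bounded, we obtain
\[
C^{-1}\,\Omega(CK)\le\omega(K)\le C\,\Omega(K),\qquad K\ge2,
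\]
for some integer $C$. Both assertions follow.
\end{proof}

\subsection{Saddle germs}
Flat structures describe all neighborhoods, and each sufficiently flat one comes from a saddle.

\begin{lema}\label{allflat}
If $N$ is non-torsion, then for every $M\ge5$ each neighborhood of type $(E,N)$ is isomorphic to $S_J$ for some $M$-flat structure $J$.
\end{lema}

\begin{proof}
By Arnold's theorem \cite{Ar}, the formal completions along $E$ of $L$ and of the given neighborhood $S$ are isomorphic. We truncate an isomorphism at order $M+1$, lift it locally to holomorphic maps, and patch these with a partition of unity. This gives a germ of $C^\infty$ diffeomorphism $(L,E)\to(S,E)$ which has the $(M+1)$-jet of a holomorphic map at each point of $E$. Let $J$ be the pull-back of the complex structure of $S$. Then $J-J_0$ is smooth and vanishes to order $M+1$ along $E$, so $J$ is $M$-flat.
\end{proof}

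\begin{prop}\label{saddle}
Let $(E,N)$ be associated with $\Lambda$, and let $J$ be $M$-flat, with $M\ge5$ and $bM\ge5$. There is a germ of biholomorphism $f_J$ of $(\C^2,0)$ with linear part $\Lambda$ such that, if $f_J$ is linearizable, then so is $S_J$.
\end{prop}

\begin{proof}
Using \eqref{coord} we lift $J$ to a $\Lambda$-invariant structure on $\{0<|z_1|^b|z_2|<R\}$. The coordinates $(x,y)$ are linear in $(\log z_1,\log z_2)$, and $|z|^M=|z_1|^{bM}|z_2|^M$. By Lemma~\ref{ext} the lift extends to a $\Lambda$-invariant complex structure near the origin, equal to $J_0$ along the axes. Let $\phi$ be a holomorphic chart for it, with $\phi(0)=0$ and $d\phi(0)=\mathrm{id}$. Then $f_J=\phi\circ\Lambda\circ\phi^{-1}$ is holomorphic, with linear part $\Lambda$.

Assume that $h\circ f_J=\Lambda\circ h$ for a germ of biholomorphism $h$. The diffeomorphism germ $\Psi=h\circ\phi$ commutes with $\Lambda$ and is holomorphic from $J$ to $J_0$. It preserves the stable axis $\{z_2=0\}$. The formula $\Lambda^{-n}\circ\Psi\circ\Lambda^n$ extends it to a germ of diffeomorphism along $\C^*\times\{0\}$ that still commutes with $\Lambda$. This germ descends to the quotient and gives a biholomorphism from $S_J$ to $(L,E)$.
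\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Assertion (2) is Theorem~\ref{main}. For assertion (1), we choose $\Lambda$ associated with $(E,N)$ and write the given neighborhood as $S_J$, using Lemma~\ref{allflat} with $M$ large. By Lemma~\ref{arith}, $\Lambda$ satisfies the Brjuno condition. So $f_J$ is linearizable by Brjuno's theorem, and $S_J$ is linearizable by Proposition~\ref{saddle}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TB}]
Sufficiency is Brjuno's theorem. If $\Lambda$ does not satisfy the Brjuno condition, then by Lemma~\ref{arith} the bundle $N$ is non-torsion and does not satisfy \eqref{B}. Let $J$ be given by Theorem~\ref{main} with $M$ large. By Proposition~\ref{saddle} the germ $f_J$ is not linearizable.
\end{proof}

\subsection{Vector fields}
We finally realize $f_J$ as a holonomy.

\begin{proof}[Proof of Theorem~\ref{TC}]
Again only the necessity has to be proved. Assume that $X$ does not satisfy the Brjuno condition. By Lemma~\ref{arith}, Theorem~\ref{main} provides an $M$-flat structure $J$, where we take $M$, $bM$ and $cM$ at least $5$. By Proposition~\ref{saddle}, $f_J$ is not linearizable.

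On $(\C^*)^3$ we write $z_j=e^{2\pi i\zeta_j}$, and we use the linear coordinates
\[
x=\zeta_1-a_1\zeta_3,\qquad y=2\pi i\,(b\zeta_1+\zeta_2+c\zeta_3),\qquad\zeta_3 .
\]
By \eqref{bc}, the translations $\zeta\mapsto\zeta+k$, $k\in\Z^3$, act on $(x,y)$ by elements of $G$. Moreover
\[
X=\frac1{2\pi i}\frac{\partial}{\partial\zeta_3},\qquad|e^y|=|z_1|^b|z_2||z_3|^c .
\]
The product of $J$ in the variables $(x,y)$ with the standard structure in the variable $\zeta_3$ is therefore a well-defined integrable structure $\widetilde J$ near the origin, outside the coordinate planes. Both $X$ and $z_3$ are holomorphic for $\widetilde J$. By Lemma~\ref{ext}, $\widetilde J$ extends across the planes, where it equals $J_0$. By continuity $X$ and $z_3$ remain holomorphic. In a $\widetilde J$-holomorphic chart tangent to the identity at $0$, the field $X$ becomes a holomorphic germ $X'$ with linear part $X$.

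The $z_3$-axis is a separatrix of $X'$. For small $\rho>0$, the set $\{z_3=\rho\}$ is a holomorphic transversal to it. In the coordinates $(z_1\rho^{-a_1},z_2\rho^{-a_2})$, the structure induced by $\widetilde J$ on this transversal is the lift of $J$ used in Proposition~\ref{saddle}, and the holonomy along $\{|z_3|=\rho\}$ is $\Lambda$. Hence the holonomy of this separatrix is holomorphically conjugate to $f_J$.

If $X'$ were linearizable, we could take the linearization tangent to the identity. It would send the separatrix to a smooth invariant curve of $X$ tangent to the $z_3$-axis. Since $a_1$ and $a_2$ are not integers, the only such curve is the axis itself, whose holonomy is $\Lambda$. Then $f_J$ would be linearizable, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ab} {\sc M. Abate}, {\it Open problems in local discrete holomorphic dynamics}, Anal. Math. Phys. {\bf 1} (2011), 261--287.

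\bibitem{Ar} {\sc V. I. Arnold}, {\it Bifurcations of invariant manifolds of differential equations and normal forms of neighborhoods of elliptic curves}, Funct. Anal. Appl. {\bf 10} (1976), 249--259.

\bibitem{Br} {\sc A. D. Brjuno}, {\it Analytic form of differential equations I, II}, Trans. Moscow Math. Soc. {\bf 25} (1971), 131--288, and {\bf 26} (1972), 199--239.

\bibitem{De} {\sc J.-P. Demailly}, {\it Complex analytic and differential geometry}, Institut Fourier, Grenoble (2012).

\bibitem{FT} {\sc S. Filip, V. Tosatti}, {\it Nonlinearizable embeddings of elliptic curves in rational surfaces}, arXiv:2605.04160 (2026).

\bibitem{GS} {\sc X. Gong, L. Stolovitch}, {\it Equivalence of neighborhoods of embedded compact complex manifolds and higher codimension foliations}, Arnold Math. J. {\bf 8} (2022), 61--145.

\bibitem{IP} {\sc Yu. S. Ilyashenko, A. S. Pyartli}, {\it Materialization of Poincar\'e resonances and divergence of normalizing series}, Trudy Sem. Petrovsk. {\bf 7} (1981), 3--49.

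\bibitem{MMS} {\sc D. Mar\'{\i}n, J.-F. Mattei, E. Salem}, {\it Topological moduli space for germs of holomorphic foliations III: complete families}, arXiv preprint (2022).

\bibitem{NW} {\sc A. Nijenhuis, W. B. Woolf}, {\it Some integration problems in almost-complex and complex manifolds}, Ann. of Math. {\bf 77} (1963), 424--489.

\bibitem{PM} {\sc R. P\'erez-Marco}, {\it Sur les dynamiques holomorphes non lin\'earisables et une conjecture de V.~I. Arnold}, Ann. Sci. \'Ecole Norm. Sup. {\bf 26} (1993), 565--644.

\bibitem{PMY} {\sc R. P\'erez-Marco, J.-C. Yoccoz}, {\it Germes de feuilletages holomorphes \`a holonomie prescrite}, Ast\'erisque {\bf 222} (1994), 345--371.

\bibitem{Po} {\sc J. P\"oschel}, {\it On invariant manifolds of complex analytic mappings near fixed points}, Exposition. Math. {\bf 4} (1986), 97--109.

\bibitem{Ue} {\sc T. Ueda}, {\it On the neighborhood of a compact complex curve with topologically trivial normal bundle}, J. Math. Kyoto Univ. {\bf 22} (1983), 583--607.

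\bibitem{Yo} {\sc J.-C. Yoccoz}, {\it Th\'eor\`eme de Siegel, nombres de Bruno et polyn\^omes quadratiques}, Ast\'erisque {\bf 231} (1995), 3--88.

\end{thebibliography}

\end{document}
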